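\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\ms}{\medskip}
\newcommand{\nd}{\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[Effectivity in Chow groups]{Undecidability of effectivity in Chow groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether an algebraic cycle on a smooth
complex projective variety is rationally equivalent to an effective cycle.
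This is already so for one-cycles in a single algebraic equivalence class on a
fixed variety. More precisely, the sets of integers $n$ for which a class
$\alpha+n\beta$ is effective are exactly the recursively enumerable sets, and
$\beta$ can be taken algebraically trivial. For divisors, such a set is a finite
union of points and arithmetic progressions.
\end{abstract}
\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth projective variety over $\C$. The first question about a
divisor class on $X$ is whether it is effective. One can decide this by
computing the sections of a line bundle. The answer also varies in a simple way.
If $\alpha$ is a divisor class and $\beta_1,\dots,\beta_c\in Pic^0(X)$, then
\begin{equation}\label{set}
\{(n_1,\dots,n_c)\in\Z^c\ :\ \alpha+n_1\beta_1+\dots+n_c\beta_c
\text{ is effective}\}
\end{equation}
is a finite union of cosets of subgroups, by G. Faltings's theorem \cite{Fa}.
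For $c=1$ this is periodicity of Skolem-Mahler-Lech type, which S. D. Cutkosky
and V. Srinivas \cite{CS} used in solving Zariski's Riemann-Roch problem for
surfaces.

In this paper, we settle the corresponding problems for cycles modulo rational
equivalence: is effectivity decidable, and which sets have the form
(\ref{set})? The effective cycles of a given degree form a projective scheme.
By D. Mumford \cite{Mu} and A. A. Roitman \cite{Ro}, those lying in a given class
form a countable union of closed subsets of it. One has to decide whether this
union is empty.

Our main result (Theorem \ref{main}) is the following.
\emph{Fix $r\geq 1$. A subset of $\Z^c$ has the form (\ref{set}), for some $X$ and
some $\alpha,\beta_i\in CH_r(X)$, if and only if it is recursively enumerable.
The $\beta_i$ can be chosen algebraically trivial, with zero Abel-Jacobi
invariants.} In particular, effectivity is undecidable on a fixed variety
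(Corollary \ref{undec}), and the analog of the Mordell-Lang theorem for Chow groups
is false. For $r\geq 2$ the variety can be chosen rational
(Proposition \ref{rat}).

The proof encodes Diophantine equations in Chow groups. Let $P$ be a point of
infinite order on an elliptic curve $E$. On the affine curve $E-\{0,P\}$, the
integers appear as the kernel of $E(\C)\to Pic(E-\{0,P\})$; the target is the
cokernel of the 1-motive $[\Z\to E]$. In \S \ref{four} we imitate this on a
\emph{projective} fourfold fibered over $E$. It carries a family of Ceresa
cycles which vanishes over $0$ and $P$, and the non-divisibility of the general
Ceresa cycle (\S \ref{ceresa}) controls the denominators. Multiplication of integers
comes from the exterior product of zero-cycles (\S \ref{theorem}). The link with
effectivity is a general construction (\S \ref{families}) which makes the members
of a given family the only effective cycles in their numerical class.

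Computational questions about cycles were studied by C. Simpson \cite{Si} and by
B. Poonen, D. Testa and R. van Luijk \cite{PTL}. Their results are positive, and
concern homological and numerical equivalence. The known negative results, surveyed in
\cite{Po}, include the theorems of J. Denef \cite{De} and of K. H. Kim and
F. W. Roush \cite{KR} on rational points over function fields. From these two papers we take
the idea of representing integers by multiples of generic points of an elliptic
curve. There the unknown is a rational map of unbounded degree; here it is a
complex point of one projective scheme. The results on torsion and divisibility that we use
are due to S. Bloch and H. Esnault \cite{BE} and to C. Schoen \cite{Sc}. They
were combined for the Ceresa cycle by A. Rosenschon and V. Srinivas \cite{RS}
and by B. Totaro \cite{To}. Recent work on the locus of rationally trivial
cycles includes \cite{Hu} and \cite{CH}, which study its closure. We know of no
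earlier undecidability result for effectivity. Two neighboring
problems are not settled here; see Remark \ref{limits}.

\subsection{Notations}
{\small
Varieties are integral, and are over $\C$ unless another field is named.

$CH_r(X)$, $CH^p(X)$ := the Chow groups, with integer coefficients.

A class is \emph{effective} if it contains a cycle with nonnegative coefficients.

For $M$, $T$ smooth and $t\in T(\C)$, a subscript $t$ denotes the restriction of a
cycle class or a vector bundle from $M\times T$ to $M\times\{t\}$.

$p:\PP(V)\to M$ is the bundle of lines in a vector bundle $V$ of rank $\rho$, and
$\xi=c_1(\cO_{\PP(V)}(1))$. The Segre class $s(V)=c(V)^{-1}$ satisfies
$s_i(V)=p_*(\xi^{\rho-1+i})$ (\cite{Fu}, Chapter 3).

$N^1H^3$ := the subgroup of $H^3$ of classes which vanish outside some divisor.

A subset of $\Z^c$ is \emph{recursively enumerable} if some algorithm lists its
elements.}

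\section{Families of cycles}\label{families}

The goal of this section is Proposition \ref{fam}. It converts the question
whether a class occurs in a given family into a question of effectivity.

\subsection{Supports}
We first show how to prescribe the support of an effective cycle.

\begin{lemma}\label{supp}
Let $H$ be a closed subset of a smooth projective variety $M$. There are a
projective bundle $X\to M$ and a homomorphism $v:CH_1(M)\to CH_1(X)$, induced by a
correspondence, with the following property. The class $v(\gamma)$ is effective
if and only if $\gamma$ is the class of an effective cycle supported on $H$.
\end{lemma}

\nd {\bf Proof.} Choose a very ample line bundle $L$ such that $H$ is the zero
set of a section $s$ of $L^{\oplus a}$. Choose a surjection
$\phi:(L^{-1})^{\oplus b}\to L^{\oplus a}$ with $b>a$, and put
$$F:=Ker\big(\cO\oplus (L^{-1})^{\oplus b}\xrightarrow{(s,\phi)}L^{\oplus a}\big).$$
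This is a vector bundle of rank $\rho\geq2$. Let $p:X=\PP(F)\to M$. The dual of $F$ is
globally generated, so $\xi$ is nef. Over $H$, the line $\cO\oplus0$ lies in
$F$. It defines a section $\sigma:H\to X$ along which $\cO_X(1)$ is trivial.

We claim that an integral curve $C\subset X$ with $\deg(\xi\cdot C)=0$ lies in
$\sigma(H)$. Since $\xi$ is relatively ample, $p$ does not contract $C$. So on the
normalization of $C$ the bundle $L^{-1}$ has negative degree, and receives no
nonzero map from the tautological line bundle, which has degree zero. The
tautological line is therefore $\cO\oplus 0$ all along $C$. This forces $s$ to
vanish on $p(C)$, and proves the claim.

By the projective bundle theorem, $\eta\mapsto(p_*\eta,\,p_*(\xi\cdot\eta))$ is an
isomorphism from $CH_1(X)$ to $CH_1(M)\oplus CH_0(M)$. Put
$$v(\gamma):=(\xi^{\rho-1}+p^*c_1(F)\,\xi^{\rho-2})\cdot p^*\gamma;$$
this is the class with image $(\gamma,0)$. If $D$ is an effective cycle on $H$,
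then $[\sigma_*D]$ has image $([D],0)$, so $v([D])$ is effective. Conversely, let
$v(\gamma)=[D']$ with $D'$ effective. The nef class $\xi$ has degree zero on $D'$,
hence on each of its components. By the claim, $p_*D'$ is supported on $H$, and
its class is $\gamma$. \qed\ms

\subsection{Complete families of integral curves}
Fix smooth projective varieties $M$ and $T$, of dimensions $n\geq3$ and $d$. Fix an
ample line bundle $L=L_M\boxtimes L_T$, and put $h=c_1(L_M)$. The next lemma is a
variant of S. Kleiman's method \cite{Kl} of representing a multiple of a cycle by a
Chern class. It will be important that the multiple depends only on $n$.

\begin{lemma}\label{bundle}
Let $\cG\in CH^{n-1}(M\times T)$. There are a vector bundle $V$ of rank $n+d$ on
$M\times T$ and a polynomial $A\in1+x\Z[x]$ such that, for all $t\in T(\C)$,
$$s(V_t)=A(h)\,\big(1+2(n-2)!\,\cG_t\big).$$
\end{lemma}

\nd {\bf Proof.} Put $q=n-1$. Write $\cG=\sum m_i[G_i]$ with subvarieties $G_i$,
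and set $\kappa'=\sum m_i[\cO_{G_i}]\in K_0(M\times T)$. Then $c_i(\kappa')=0$ for
$0<i<q$, and $c_q(\kappa')=(-1)^{q-1}(q-1)!\,\cG$ (\cite{Fu}, Examples 15.3.1 and
15.3.6). Put $\kappa=(-1)^q\kappa'+(\kappa')^{\vee}$. Since $2q>n$, a product of
two Chern classes of $\kappa'_t$ of positive degree is zero. Hence
$$c_i(\kappa_t)=\big((-1)^q+(-1)^i\big)\,c_i(\kappa'_t)\qquad(i>0).$$
The term $i=n$ vanishes, and we get $c(\kappa_t)^{-1}=1+2(n-2)!\,\cG_t$.

It remains to find $V$ of rank $n+d$ whose class equals $\kappa$ modulo the
subgroup generated by the powers of $L$. Write $\kappa=[V']-[V'']$. The bundle
$V''$ is a subbundle of a sum of copies of a power of $L$. If $V'''$ is the
quotient, then $V=V'\oplus V'''$ has the required class. If its rank is too
small, add trivial summands. If its rank exceeds $n+d=\dim(M\times T)$, a general
section of $V\otimes L^j$ vanishes nowhere for large $j$; replace $V$ by
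$V/L^{-j}$ and repeat. \qed\ms

We need O. Benoist's form of Bertini's theorem (\cite{Be}, Th\'eor\`eme 1.3).

\begin{theorem}\label{bert} {\rm (Benoist)}
Let $W\subset\PP^a$ be a closed subvariety of dimension at least two, and let
$e\geq2$. Consider the hypersurfaces of degree $e$ whose intersection with $W$
fails to be irreducible, generically reduced and of codimension one in $W$. They
form a set of codimension at least $e-1$ in the space of all hypersurfaces of degree $e$.
\end{theorem}

\begin{proposition}\label{fam}
Put $N=2(n-2)!\,(d+2)^{2n+d-2}$. Let $\cG\in CH^{n-1}(M\times T)$ be such that the
classes $\cG_t$ are algebraically trivial. There are a smooth projective variety
$X$, a class $\alpha\in CH_1(X)$, and a homomorphism $u:CH_1(M)\to CH_1(X)$
induced by a correspondence, such that for every algebraically trivial
$\gamma\in CH_1(M)$,
$$\alpha+u(\gamma)\text{ is effective}\iff
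\gamma=N\cG_t\text{ for some }t\in T(\C).$$
\end{proposition}

\nd {\bf Proof.} Take $V$ as in Lemma \ref{bundle}. Embed $\PP(V)$ in a
projective space $\PP^a$ by $\cO(1)\otimes L^j$ with $j$ large, and let $\zeta$ be the
hyperplane class. The fibers $\PP(V_t)$ of $\PP(V)\to T$ are smooth varieties of
dimension $D=2n+d-1$.

Put $e=d+2$. Consider the pairs consisting of a point $t$ and a hypersurface of
degree $e$ whose intersection with $\PP(V_t)$ is not integral of dimension $D-1$.
They form a constructible set. A generically reduced Cohen-Macaulay scheme is reduced,
so by Theorem \ref{bert} this set has codimension at least $d+1$ over each $t$.
It therefore cannot dominate the space of hypersurfaces. Thus a general
hypersurface cuts \emph{every} fiber in an integral Cohen-Macaulay scheme of dimension $D-1$.
The same argument applies to the new fibers. After $D-1$ steps we obtain a closed
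subscheme $H\subset\PP(V)$ all of whose fibers $C_t$ over $T$ are integral curves.
The class of $C_t$ in $\PP(V_t)$ is $(e\zeta)^{D-1}$.

On $\PP(V_t)$ we have $\zeta=\xi+jh$. We expand the powers of $\zeta$, push forward by
$p:\PP(V_t)\to M$, and apply Lemma \ref{bundle}. Only $s_{n-1}(V_t)$ and $s_n(V_t)$
depend on $t$, and we find
\begin{equation}\label{push}
p_*[C_t]=\gamma_1+N\cG_t,\qquad p_*(\zeta\cdot[C_t])=\gamma_0+b\,h\cdot N\cG_t .
\end{equation}
Here $\gamma_1\in CH_1(M)$, $\gamma_0\in CH_0(M)$ and $b=A'(0)+Dj\in\Z$ are
independent of $t$.

Embed $T$ in $\PP^{l}$, with hyperplane class $\eta$, and regard $H$ as a closed
subset of $M'=M\times\PP^a\times\PP^{l}$. Multiplying by $1,\zeta,\eta$ and pushing
forward to $M$ identifies $CH_1(M')$ with $CH_1(M)\oplus CH_0(M)\oplus CH_0(M)$.
Put $\alpha'=(\gamma_1,\gamma_0,0)$ and $w(\gamma)=(\gamma,\,b\,h\cdot\gamma,\,0)$.
By (\ref{push}),
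$$[C_t]=\alpha'+w(N\cG_t)\quad\text{in } CH_1(M').$$

Conversely, let $\gamma$ be algebraically trivial, and suppose that
$\alpha'+w(\gamma)$ is the class of an effective cycle on $H$. This cycle has
$\eta$-degree zero. So each of its components lies in a fiber $C_t$, and is equal
to that fiber. Its $\zeta$-degree is $\deg\gamma_0$, which is also the (positive)
$\zeta$-degree of each $C_t$. Hence the cycle is a single $C_t$, and
$\gamma=N\cG_t$.

Now apply Lemma \ref{supp} to $H\subset M'$, and take $\alpha=v(\alpha')$ and
$u=v\circ w$. \qed\ms

\section{The Ceresa cycle}\label{ceresa}

Let $(C,o)$ be a pointed smooth projective curve of genus three, embedded in its
Jacobian $J$ by $x\mapsto[x]-[o]$. Its \emph{Ceresa cycle} is the homologically
trivial one-cycle $z=[C]-(-1)_*[C]$. If $C$ is hyperelliptic and $o$ is a
Weierstrass point, then $z$ is the zero cycle.

\subsection{A family of curves}\label{curves}
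Consider the affine space of triples $(f_4,f_2,s)$. Here $s$ is a scalar, and
$f_4,f_2$ are forms in $x_0,x_1,x_2$, of degrees four and two, which vanish at
$(1:0:0)$. Let $B$ be the open subset where
$$y^2=f_4,\qquad sy=f_2$$
defines a smooth curve in $\PP(1,1,1,2)$. We get a family of curves of genus
three over $B$, defined over $\Q$, with the section $o=(1:0:0:0)$. For $s\neq0$ the
curve is the plane quartic $f_2^2=s^2f_4$, so $B$ dominates the moduli space of curves of genus three.
For $s=0$ and general $f_4,f_2$, it is a double cover of a conic ramified at $o$.

We fix a point $b_0\in B(\Q)$ of the second kind, so that its Ceresa cycle is zero.
We also fix a point $b_1\in B(\C)$ whose coordinates are algebraically independent
over $\Q$. From now on, $J$ and $z$ are the Jacobian and the Ceresa cycle at
$b_1$, and $\theta$ is the class of a theta divisor.

\subsection{Non-divisibility}
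We recall three known results.\ms

(a) (Bloch-Esnault) For a very general principally polarized complex abelian
threefold, such as $J$, and any prime $\ell$, one has
$N^1H^3(J,\Z/\ell)\neq H^3(J,\Z/\ell)$. This is \cite{BE}, Theorem 1.2, applied
as in \cite{RS} and \cite{To}.

(b) (Merkurjev-Suslin) For a smooth complex projective variety, the subgroup of
$CH^2$ killed by $\ell$ is a quotient of $N^1H^3(-,\Z/\ell)$ (\cite{MS}, \S 18).

(c) (Johnson, Hain) Let $\cT$ be the set of classes in $H^3(J-|z|,\Z)$ whose
boundary in $H^4_{|z|}(J,\Z)$ is the class of $z$. It is a torsor under
$H^3(J,\Z)$. In a family of pointed curves, a loop whose monodromy $\phi$ lies in the
Torelli group acts on $\cT/\theta H^1$ as translation by $\pm2\tau(\phi)$
(\cite{Ha}, \S 6). Here $\tau$ is the Johnson homomorphism, which maps the Torelli
group onto the lattice $H^3(J,\Z)/\theta H^1(J,\Z)$ \cite{Jo}.\ms

The next statement is essentially in \cite{RS} and \cite{To}. We include the
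argument because we need it modulo torsion.

\begin{proposition}\label{nondiv}
There is a finite set $\Sigma$ of primes such that, for $\ell\notin\Sigma$, the
class of $z$ in $CH^2(J)/{torsion}$ is not divisible by $\ell$.
\end{proposition}

\nd {\bf Proof.} Let $F=\C(B)$. There is an isomorphism of fields
$\bar F\cong\C$ carrying the coordinate functions to the coordinates of $b_1$. So
we may regard $(J,z)$ as the geometric generic fiber of the family. The Galois
group $G$ of $F$ then acts by monodromy on cohomology, which we take with
coefficients in $\Z/\ell$.

Since $B$ dominates the moduli space, its monodromy has finite index in the
mapping class group. Hence the following hold for all $\ell$ outside a finite set $\Sigma$ containing $2$.
First, $G$ acts on $H^1(J)$ through the whole of $Sp_6(\Z/\ell)$, and so acts
irreducibly on $H^3(J)/\theta H^1(J)$. Second, by (c), $G$ has no fixed point on
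$\cT_\ell/\theta H^1(J)$, where $\cT_\ell$ is the torsor of (c) with
coefficients in $\Z/\ell$. The subgroup $N^1H^3(J)$ is $G$-stable and contains
$\theta H^1(J)$. By (a), the two are equal.

Suppose that $z\in\ell\,CH^2(J)$. Then there is a divisor $D\supset|z|$ such
that $z\in\ell\,CH_1(D)$. Adding its conjugates, we may assume that $D$ is
$G$-stable. The class of $z$ in $H^4_D(J)$ is zero. So the restriction to $J-D$
of any element of $\cT_\ell$ comes from $H^3(J)$. It follows that the elements of
$\cT_\ell$ which vanish on $J-D$ form a nonempty set. This set is $G$-stable, and
any two of its elements differ by an element of $N^1H^3(J)=\theta H^1(J)$. We get
a fixed point on $\cT_\ell/\theta H^1(J)$, a contradiction.

It remains to see that the torsion subgroup of $CH^2(J)$ is $\ell$-divisible.
Multiplication by $\theta^2$, followed by the Albanese map, is twice an isomorphism
$Pic^0(J)\to J$. Hence multiplication by $\theta$ embeds the $\ell$-primary torsion
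$(\Q_\ell/\Z_\ell)^6$ of $Pic^0(J)$ in that of $CH^2(J)$. The image is divisible, so it has a
complement. By (b), at most $\ell^6$ elements of $CH^2(J)$ are killed by $\ell$. So the
complement is zero. \qed\ms

We fix such a set $\Sigma$, and put $R=\Z[1/\ell:\ell\in\Sigma]$.

\section{A fourfold}\label{four}

Let $k_0\subset\C$ be the algebraic closure of $\Q(b_1)$. Fix an elliptic curve $E$
in Weierstrass form, with coordinates $x,y$, whose $j$-invariant is not in $k_0$.
In particular $End(E)=\Z$. Let $k\subset\C$ be a countable algebraically closed
field containing $k_0$ and the coefficients of $E$. We shall use Theorem 0.2 of
\cite{Sc}:

\begin{theorem}\label{schoen} {\rm (Schoen)}
Let $k_0\subset k$ be algebraically closed subfields of $\C$, let $W$ be a smooth
projective variety over $k_0$, and let $E$ be an elliptic curve over $k$ with
$j(E)\notin k_0$. The exterior product
$$CH^p(W)\otimes CH^1(E)_{tor}\to CH^{p+1}(W_k\times E)$$
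is injective.
\end{theorem}

Together with Proposition \ref{nondiv}, this shows that
\begin{equation}\label{ext}
z\times([e]-[0])\neq0\quad\text{in }CH_1(J_k\times E)
\end{equation}
for every point $e\in E(k)$ of prime order $\ell\notin\Sigma$.

\subsection{Construction}
The formula
$$\lambda\mapsto b_0+\frac{2\lambda}{1+\lambda^2}\,(b_1-b_0)$$
defines a morphism $U\to B$ over $k_0$, where $U\subset\PP^1$ is an open subset
containing $0$, $1$ and $\infty$. It sends $0$ and $\infty$ to $b_0$, and $1$ to $b_1$.
Let $\cJ\to\PP^1$ be a smooth projective variety over $k_0$ whose restriction to $U$
is the resulting family of Jacobians. Let $\cZ\in CH^2(\cJ)$ be the closure of the family of
Ceresa cycles.

Let $P\in E(\C)$ be a point which is not in $E(k)$, and put $K=k(P)$. Consider
the double cover
$$g=1-\frac{x}{x(P)}:\ E\to\PP^1,$$
and put $Y_P=\cJ\times_{\PP^1}E$, with projections $q$ to $\cJ$ and $\pi$ to $E$.
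Each branch point of $g$ is $\infty$, or $1$, or transcendental over $k$. So all of them
lie in $U$, and $Y_P$ is a smooth projective fourfold. It is defined over $K$.

\begin{definition}
The homomorphism $\Gamma_P:E(\C)\to CH_1(Y_P)$ is given by
$$\Gamma_P(a)=q^*\cZ\cdot\pi^*([a]-[0]).$$
Its kernel is denoted by $\Lambda_P$.
\end{definition}

The additivity of $\Gamma_P$ is Abel's theorem. The group $\Lambda_P$ is stable under
$Aut(\C/K)$.

\subsection{The kernel}

\begin{proposition}\label{kernel}
{\rm (i)} $\Lambda_P$ contains $P$.

{\rm (ii)} $\Lambda_P$ has no element of prime order $\ell\notin\Sigma$.

{\rm (iii)} $\Lambda_P$ is contained in $E(\bar K)$.
\end{proposition}

\nd {\bf Proof.} If $g(a)\in U$, then $q^*\cZ\cdot\pi^*[a]$ is the class of the Ceresa
cycle in the fiber of $\pi$ over $a$. This cycle is zero for $a=P$ and for $a=0$,
since $g(P)=0$ and $g(0)=\infty$. This proves (i).

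For (ii), suppose that $\Gamma_P(e)=0$ with $e$ of order $\ell\notin\Sigma$. Chow
groups inject under extensions of algebraically closed fields. So the equality already
holds over a finite extension $K'$ of $K$. Put $\epsilon=1/x(P)$. Let
$\cO\supset k$ be a discrete valuation ring of $K'$ whose maximal ideal contains
$\epsilon$; its residue field is $k$. The function $x$ is regular on
$E^\circ=E-\{0\}$. So $g=1-\epsilon x$ extends to a morphism
$E^\circ_{\cO}\to\PP^1$, which has the constant value $1$ on the special fiber. Put
$$\mathcal Y=\cJ\times_{\PP^1}E^\circ_{\cO}.$$
The generic fiber of $\mathcal Y$ is the open subset $\pi^{-1}(E^\circ)$ of $Y_P$, over $K'$. The special
fiber is $J_k\times E^\circ$.

On the generic fiber, $\Gamma_P(e)$ is the class of the Ceresa cycle over $e$. The
$\cO$-point $1-\epsilon x(e)$ of $\PP^1$ lies in $U$. So the two curves in this cycle extend to
smooth curves over $\cO$, and the specialization homomorphism (\cite{Fu},
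\S 20.3) sends the cycle to $z\times[e]$. Hence $z\times[e]=0$ in
$CH_1(J_k\times E^\circ)$. By the localization sequence,
$z\times[e]=z'\times[0]$ in $CH_1(J_k\times E)$ for some $z'\in CH_1(J_k)$.
Pushing forward to $J_k$ gives $z'=z$. This contradicts (\ref{ext}).

For (iii), suppose that $a\in\Lambda_P$ is not in $E(\bar K)$. For any torsion
point $e$, both $a$ and $a+e$ are generic points of $E$ over $\bar K$. They are
therefore conjugate under $Aut(\C/K)$, and $e\in\Lambda_P$. This contradicts (ii). \qed\ms

Let $\omega$ be a nonzero invariant differential on $E$ over $k$. For $a\in E(\C)$, put
$$\delta a:=a^*\omega\in\Omega^1_{\C/k}.$$
The map $\delta$ is a homomorphism with kernel $E(k)$, and it commutes with $Aut(\C/k)$.

\begin{corollary}\label{integral}
Let $a\in\Lambda_P$. Then $\delta a=f\,\delta P$ for a unique $f\in\bar K$. If $f$
lies in $k$, then it lies in $R$.
\end{corollary}

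\nd {\bf Proof.} The first assertion follows from Proposition \ref{kernel} (iii),
since $\delta P$ is a basis of $\Omega^1_{\bar K/k}$. Suppose that $f\in k$. For
$\sigma\in Gal(\bar K/K)$ we have $\delta(\sigma a)=\delta a$, so
$\sigma a-a\in E(k)$. Thus $\sigma\mapsto\sigma a-a$ is a homomorphism, and its
image is a finite subgroup of $\Lambda_P$. By Proposition \ref{kernel} (ii), the
order $m$ of this subgroup is a unit of $R$. The point $ma$ is Galois invariant, so it
lies in
$$E(K)=Mor_k(E,E)=E(k)\oplus\Z P.$$
Applying $\delta$, we get $mf\in\Z$. \qed\ms

\section{An undecidability theorem}\label{theorem}

We keep the notations of \S \ref{four}. Fix points $P,Q\in E(\C)$ such that $x(P)$
and $x(Q)$ are algebraically independent over $k$. Then
\begin{equation}\label{indep}
\delta P\wedge\delta Q\neq0,\qquad\overline{k(P)}\cap\overline{k(Q)}=k.
\end{equation}

\subsection{Symbols}
For $a,b\in E(\C)$, put
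$$\{a,b\}:=([a]-[0])\times([b]-[0])\in CH_0(E\times E).$$
This symbol is additive in each variable. It has degree zero and lies in the
kernel of the Albanese map.

\begin{lemma}\label{mum} {\rm (Mumford)}
There is a homomorphism $\mu:CH_0(E\times E)\to\Omega^2_{\C/k}$ with
$\mu\{a,b\}=\delta a\wedge\delta b$.
\end{lemma}

\nd {\bf Proof.} Let $\Omega=pr_1^*\omega\wedge pr_2^*\omega$, and send a point
$w\in(E\times E)(\C)$ to $w^*\Omega$. Suppose that $\sum m_i[w_i]$ is
rationally trivial. The points $w_i$ and the rational equivalence spread out over a
smooth $k$-variety whose function field is contained in $\C$. After shrinking it, we obtain a family of
rationally trivial zero-cycles. Mumford's theorem (\cite{Mu}; \cite{Vo}, \S 10.2)
says that the two-form $\sum m_iw_i^*\Omega$ induced on the base of such a family
is zero. \qed\ms

\subsection{Diophantine sets}

\begin{lemma}\label{dio}
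Let $S\subset\Z^c$ be recursively enumerable. There are polynomials
$F_1,\dots,F_s\in\Z[x_1,\dots,x_m]$ of degree at most two, with $m\geq c$, such that

{\rm (i)} every element of $S$ is $(x_1,\dots,x_c)$ for a common zero in $\Z^m$;

{\rm (ii)} every common zero in $R^m$ has $(x_1,\dots,x_c)\in S$.
\end{lemma}

\nd {\bf Proof.} By the Davis-Putnam-Robinson-Matiyasevich theorem \cite{Ma}, $S$ is
the projection of the set of integer solutions of a polynomial equation. By
J. Robinson (\cite{Rob}, \S 3), for each prime $\ell$ there is a set, lying between
$\Z$ and $\Z_{(\ell)}$, which is the projection of the set of rational solutions of a
polynomial equation. Impose this condition on each of the original variables, for each
$\ell\in\Sigma$. Write each auxiliary rational unknown as
$y_0/(1+y_1^2+y_2^2+y_3^2+y_4^2)$ with new unknowns $y_i$, and clear denominators. By
the four squares theorem, the resulting system satisfies (i). In any solution over $R$ the original
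variables are integers, so it satisfies (ii). Finally, lower the degree to two by introducing
new variables for products. \qed\ms

Given such a system, put $T=E^{2m}$, with points $t=(a_1,b_1,\dots,a_m,b_m)$. Let
$F_j^\sharp(t)\in CH_0(E\times E)$ be obtained from $F_j$ by the following
substitution of monomials:
$$x_ix_{i'}\mapsto\{a_i,b_{i'}\}\quad(i\leq i'),\qquad x_i\mapsto\{a_i,Q\},\qquad
1\mapsto\{P,Q\}.$$

\begin{proposition}\label{code}
A point $(n_1,\dots,n_c)\in\Z^c$ lies in $S$ if and only if the following system has a
solution $t\in T(\C)$:
\begin{align}
\Gamma_P(a_i)=0,\quad\Gamma_Q(b_i)&=0&&(1\leq i\leq m),\label{e1}\\
\{a_i,Q\}-\{P,b_i\}&=0&&(1\leq i\leq m),\label{e2}\\
F_j^\sharp(t)&=0&&(1\leq j\leq s),\label{e3}\\
\{a_i,Q\}&=n_i\{P,Q\}&&(1\leq i\leq c).\label{e4}
\end{align}
\end{proposition}

\nd {\bf Proof.} If the point lies in $S$, extend it to a common zero $(x_i)\in\Z^m$ of the
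$F_j$, and take $a_i=x_iP$ and $b_i=x_iQ$. Then (\ref{e1}) holds by Proposition
\ref{kernel} (i). The other equations hold because the symbol is bilinear.

Conversely, let $t$ be a solution. By (\ref{e1}) and Corollary \ref{integral},
$$\delta a_i=f_i\,\delta P,\qquad\delta b_i=f'_i\,\delta Q,\qquad
f_i\in\overline{k(P)},\quad f'_i\in\overline{k(Q)}.$$
Applying $\mu$ to (\ref{e2}) and using (\ref{indep}), we get $f_i=f'_i\in k$. So
$f_i\in R$, by Corollary \ref{integral} again. Now
$$\mu(F_j^\sharp(t))=F_j(f_1,\dots,f_m)\,\delta P\wedge\delta Q,$$
so $(f_i)$ is a common zero of the $F_j$. Applying $\mu$ to (\ref{e4}) gives $f_i=n_i$
for $i\leq c$. We conclude by Lemma \ref{dio} (ii). \qed\ms

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $r,c\geq1$. For a subset $S\subset\Z^c$, the following are equivalent:

{\rm (i)} $S$ is recursively enumerable.

{\rm (ii)} There are a smooth complex projective variety $X$ and classes
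$\alpha,\beta_1,\dots,\beta_c$ in $CH_r(X)$ such that
$$S=\{(n_1,\dots,n_c):\alpha+n_1\beta_1+\dots+n_c\beta_c\text{ is effective}\}.$$

In {\rm (ii)}, the $\beta_i$ can be chosen algebraically trivial, with zero
Abel-Jacobi invariants.
\end{theorem}

\nd {\bf Proof.} We begin with (ii) $\Rightarrow$ (i). The variety and cycles
representing the classes are defined over the algebraic closure $k'$ of a finitely
generated field. This is a computable field. A class defined over $k'$ which is
effective over $\C$ is effective over $k'$: spread out the effective cycle and the
rational equivalence, and specialize them at a general $k'$-point. One can
list all effective cycles on $X$ over $k'$, and all cycles on $X\times\PP^1$ whose components
dominate $\PP^1$. Fibers and equalities of cycles are computable by primary
decomposition. So one can list $S$.

Now assume (i), and let $r=1$. Take the system of Proposition \ref{code}, and put
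$$M=Y_P^m\times Y_Q^m\times(E\times E\times\PP^1)^{m+s+c}.$$
There is one factor for each equation. We embed $CH_0(E\times E)$ in
$CH_1(E\times E\times\PP^1)$ by taking the product with $\PP^1$. Embed each factor in
$M$ by fixing base points in the other factors. The resulting map from the direct sum of the
groups $CH_1$ of the factors to $CH_1(M)$ is injective, since the
push-forwards to the factors give a left inverse.

Let $\Phi(t)\in CH_1(M)$ be the image of the tuple of left sides of
(\ref{e1})--(\ref{e4}). Let $\gamma_i\in CH_1(M)$ be the image of $\{P,Q\}$,
placed in the factor belonging to the $i$-th equation of (\ref{e4}). Proposition
\ref{code} says that
\begin{equation}\label{image}
(n_1,\dots,n_c)\in S\iff n_1\gamma_1+\dots+n_c\gamma_c\in\Phi(T(\C)).
\end{equation}

Write $\Phi=\Phi_2+\Phi_1+\Phi_0$, collecting the terms which are bilinear, linear
and constant in $t$. Each $\Phi_j$ is given by a cycle on $M\times T$, built from the
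divisor $\Delta-\{0\}\times E$ on $E\times E$. Its values are algebraically trivial,
and $\Phi_j(\nu t)=\nu^j\Phi_j(t)$ for positive integers $\nu$. Let $N$ be the integer of Proposition \ref{fam}.
It depends only on the dimensions of $M$ and $T$. Dividing $P$ by $N$ in $E(\C)$, we can
write $\Phi_0=N\Phi'_0$ with $\Phi'_0$ algebraically trivial. Put
$$\cG=N\Phi_2+\Phi_1+\Phi'_0 .$$
Then $N\cG_t=\Phi(Nt)$. Since $T(\C)$ is divisible, the classes $N\cG_t$ form exactly
the set $\Phi(T(\C))$.

Apply Proposition \ref{fam} to $\cG$, and put $\beta_i=u(\gamma_i)$. By
(\ref{image}), this proves (ii) for $r=1$. Each $\beta_i$ is the image of $\{P,Q\}$
under a correspondence. So it is algebraically trivial, with zero Abel-Jacobi
invariant.

For $r>1$, replace $X$ by $X\times\PP^{r-1}$ and each class $\gamma$ by
$\gamma\times[\PP^{r-1}]$. The new class is effective if and only if $\gamma$ is, as one
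sees by restricting an effective cycle to a general fiber over $\PP^{r-1}$. \qed\ms

\begin{corollary}\label{undec}
There is a smooth complex projective variety $X$, defined over a finitely generated
field, for which no algorithm decides whether a given one-cycle defined over that field is
rationally equivalent on $X$ to an effective cycle. This remains true if the cycles are
confined to a single algebraic equivalence class.
\end{corollary}

\nd {\bf Proof.} Apply Theorem \ref{main} to a subset of $\Z$ which is recursively
enumerable but not decidable. \qed\ms

\section{Rational varieties}

\begin{proposition}\label{rat}
If $r\geq2$, the variety in Theorem \ref{main} can be chosen rational.
\end{proposition}

\nd {\bf Proof.} Taking products with projective spaces, we reduce to $r=2$. Start from
a variety $X$ given by the case $r=1$. Embed it in a linear subspace of codimension two of
$\PP^l$, and let $X'$ be the blow-up of $\PP^l$ along $X$. Let $i:D\to X'$ be the
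exceptional divisor, with projection $p:D\to X$. The normal bundle of $X$ has a summand
$\cO(1)^{\oplus2}$, so $D$ contains $X\times\PP^1$. For $\gamma\in CH_1(X)$, put
$\gamma'=i_*(\gamma\times[\PP^1])\in CH_2(X')$. It suffices to show that $\gamma'$ is
effective if and only if $\gamma$ is.

One implication is clear. Suppose that $\gamma'$ is the class of an effective cycle $W$. The
square of the hyperplane class of $\PP^l$ has degree zero on $\gamma'$. So each
component of $W$ is contracted in $\PP^l$, and lies in $D$. Since $i^*i_*$ is
multiplication by $-\xi$,
$$\gamma=-p_*i^*\gamma'=p_*(\xi\cdot[W]).$$
A component of $W$ which maps to a point contributes zero to the right side. One which maps onto
a curve contributes a positive multiple of that curve. So $\gamma$ is effective. \qed\ms

\begin{remark}\label{limits}
Theorem \ref{main} does not say whether one can decide if two \emph{given} cycles are
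rationally equivalent. Nor does it cover zero-cycles, for which Lemma \ref{supp} is not
available. Also, the varieties are constructed with transcendental parameters, so we
make no claim about varieties over $\bar\Q$.
\end{remark}

\end{document}
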